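\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fa}{\mathfrak{a}}

\title[Critical FPP and the CLE$_4$ metric]{Critical first-passage percolation for the four-state Potts model and the CLE$_4$ metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider first-passage percolation on $\mathbb{Z}^2$ in which the open edges of the critical random-cluster model with $q=4$ have passage time $0$ and the closed edges have passage time $1$. For the first-passage time $c_n$ from $0$ to distance $n$, we prove
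\[\lim_{n\to\infty}\frac{c_n}{(\log n)^2}=\frac1{8\pi^2}~a.s.,\qquad \lim_{n\to\infty}\frac{Ec_n}{(\log n)^2}=\frac1{8\pi^2}.\]
We also identify the scaling limit. At mesh $\delta$, the passage times between macroscopic clusters, divided by $\frac12|\log\delta|$, converge to the conformally invariant metric on the loops of CLE$_4$, with the boundary of the domain collapsed to a point. Both results follow from sharp asymptotics for the probability that a macroscopic cluster touches a free boundary, which hold uniformly over all simply connected domains.
\end{abstract}
\maketitle

\section{Introduction}
First-passage percolation (FPP) goes back to Hammersley and Welsh \cite{HW65}, and the book \cite{ADH17} surveys the subject. The model is called critical when the edges or sites of passage time zero form a critical percolation. For independent Bernoulli weights in the plane, the passage time to distance $n$ has order $\log n$ \cite{CCD86} and Gaussian fluctuations \cite{KZ97}. On the triangular lattice, conformal invariance yields the exact constants. This was shown by Yao \cite{Yao18} for an interior starting point, by Jiang and Yao \cite{JY16} for a boundary starting point, and by Damron, Hanson and Lam \cite{DHL23} for general weights. In that setting the passage time between two macroscopic clusters remains an integer in the scaling limit. Here we study the critical FPP attached to the four-state Potts model. We find its exact growth rate, and we show that its rescaled passage times converge to a real-valued, conformally invariant geodesic metric.

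Informally, the open clusters are islands on which travel is free, and a traveller pays one coin for each closed edge. In Bernoulli percolation two large neighboring islands touch with positive probability. In our model an island of size $n$ touches the island around it with probability about $2/\log n$. The traveller must then cross about $\log n$ small islands to pass from one to the other.

For a finite subgraph $G$ of $\mathbb Z^2$, let $\phi_G$ be the probability measure that gives a set $\omega$ of open edges a weight proportional to $2^{|\omega|}4^{k(\omega)}$, where $k(\omega)$ is the number of clusters. This is the \textbf{critical random-cluster model with $q=4$} and free boundary conditions. Let $\phi$ be its limit as $G\uparrow\mathbb Z^2$. The \textbf{passage time} of a path is its number of closed edges, and $T(A,A')$ is the least passage time of a path from $A$ to $A'$. Put $c_n=T(0,\{x:|x|\ge n\})$. Our first result gives the growth rate.

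\begin{theorem}\label{thmlln}
Under $\phi$,
\[\lim_{n\to\infty}\frac{c_n}{(\log n)^2}=\frac1{8\pi^2}~a.s.,\qquad \lim_{n\to\infty}\frac{Ec_n}{(\log n)^2}=\frac1{8\pi^2}.\]
\end{theorem}

A \textbf{lattice domain} is a finite connected subgraph $G$ of $\mathbb Z^2$ whose bounded faces are unit squares. Let $\partial G$ be the set of its vertices of degree less than four. To define passage times $T=T_G$ in $G$, we add a vertex $\partial$ and join it to each vertex of $\partial G$ by a closed edge. The \textbf{fill} $\Fill(K)$ of a compact set $K$ is its union with the bounded components of its complement. For a vertex $z$, let $\cC(z)$ be the outermost cluster whose fill contains $z$. A point that is not a vertex is replaced by a nearest vertex.

Averous, Duminil-Copin, He, Lammers and Manolescu \cite{ADHLM26} proved that the cluster boundaries converge to the conformal loop ensemble CLE$_4$. Its loops are disjoint, so this convergence does not by itself determine any passage time. Werner and Wu \cite{WW13} defined a conformally invariant distance from the loops of CLE$_4$ to the boundary. Kammerer, Kavvadias, Miller and Tian \cite{KKMT1,KKMT2,KKMT3} extended it to a metric $d$ on the outermost loops, which they obtained as the limit of the graph metric of CLE$_\kappa$ as $\kappa\downarrow4$. (They report that Sheffield, Watson and Wu also constructed $d$, in unpublished work.) Write $\ell(z)$ for the outermost loop around $z$ in a domain $U$. The metric is normalized so that $d(\ell(z),\partial U)$ has mean one.

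\begin{theorem}\label{thmmetric}
Let lattice domains $G_\delta\subset\delta\mathbb Z^2$ converge in the Carath\'eodory sense to a bounded simply connected domain $U$, and put $\fa=\frac12|\log\delta|$. Under $\phi_{G_\delta}$, as $\delta\downarrow0$,
\begin{align*}
\fa^{-1}T(\cC(z),\partial)&\to d(\ell(z),\partial U),\\
\fa^{-1}T(\cC(z),\cC(z'))&\to\min\big\{d(\ell(z),\ell(z')),\ d(\ell(z),\partial U)+d(\ell(z'),\partial U)\big\}.
\end{align*}
The convergence is in distribution, jointly for any finite set of points $z,z'\in U$ and jointly with the convergence of the loops.
\end{theorem}

\begin{remark}
Collapsing the boundary is what the full-plane model requires. Given a cluster under $\phi$, the vertices in its holes form lattice domains with independent free measures, and the cluster itself acts as the vertex $\partial$.
\end{remark}

Let $\Omega_G$ be the component containing $G$ of the plane minus the edges dual to those not in $G$. It is a simply connected union of unit squares. Let $L(G,z)$ be the logarithm of its conformal radius seen from $z$. A \textbf{stub} $b$ is a half of an edge not in $G$ that is attached to a vertex $v(b)$ of $G$. Its tip is a prime end of $\Omega_G$. For an arc $I$ of prime ends, write $b\in I$ if the tip lies in $I$, and put $S_I=\{v(b):b\in I\}$. Theorems \ref{thmlln} and \ref{thmmetric} rest on the following estimate, in which the boundary may be arbitrarily rough.

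\begin{theorem}\label{thmtouch}
Let $|I|$ be the harmonic measure of $I$ seen from $z$. As $L(G,z)\to\infty$, uniformly in $G$, $z$ and $I$,
\[\phi_G[\cC(z)\cap S_I\ne\emptyset]=\frac{2|I|+o(1)}{L(G,z)}.\]
\end{theorem}

\begin{remark}
The expected number of stubs attached to $\cC(z)$ is asymptotic to $4L/\pi^2$, where $L=L(G,z)$ (Lemma \ref{lemfirst}). So touching is rare, but when it occurs the mean number of contacts is about $2L^2/\pi^2$. The logarithm in the first moment corresponds to a correction predicted for the open Heisenberg chain \cite{AQ99}. We do not treat the variance of $c_n$ or other laws for the positive weights.
\end{remark}

As in \cite{Yao18,JY16}, we decompose $c_n$ along nested clusters and use their conformal radii. The new difficulty is Theorem \ref{thmtouch}, which concerns an event that disappears in the scaling limit. An exact identity gives the expected number of contacts. A ratio limit theorem then lets us compute, from CLE$_4$, the probability that one cluster touches two given arcs in terms of the probabilities for each arc. This gives a quadratic recursion over dyadic arcs, like the one for the survival probability of a critical branching process. Makarov's dyadic martingale \cite{Mak90} removes the dependence on the shape of the domain. All three theorems use \cite{ADHLM26}, and only Theorem \ref{thmmetric} uses \cite{KKMT3}.

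Section \ref{secpre} contains the exact identity, basic estimates and the results that we cite. Section \ref{secfac} proves the ratio limit theorem and its consequences. Theorem \ref{thmtouch} is proved in Section \ref{sectouch}, and Theorem \ref{thmlln} in Section \ref{seclln}. Section \ref{secexp} treats passage times to the boundary, and Section \ref{secmetric} completes the proof of Theorem \ref{thmmetric}.

\section{Preliminaries}\label{secpre}
\subsection{Definitions and discrete estimates}
The letters $c,C$ denote positive constants that do not depend on the lattice domain, and $\asymp$ means equality up to such constants. We write $S\lr Z$ if an open path joins the vertex sets $S$ and $Z$. We use the FKG inequality, comparison of boundary conditions and finite energy \cite{Gri06}. We also use the RSW estimates of \cite{DST17}: primal and dual crossings of a rectangle of fixed shape have probability bounded below, for any boundary conditions at a comparable distance.

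If clusters are revealed one at a time, the remaining vertices carry the free measure. A cluster is \textbf{touching} if it meets $\partial G$. To \textbf{peel} $G$ is to delete the fills of all touching clusters. The remaining components are lattice domains with independent free measures. An outermost cluster is deleted in the $j$th peeling exactly when its passage time to $\partial$ is $j$.

For a vertex $z$, let $u_z(S)$ be the $\phi_G$-probability that $z$ lies in the fill of a cluster meeting $S$. Let $N(z)$ be the number of loops around $z$ in the usual loop representation on the medial lattice. The next identity is a summed form of the relation satisfied by the $q=4$ parafermionic observable \cite{DC12,DST17}.

\begin{proposition}\label{propid}
For every lattice domain and every vertex $z$, we have $\sum_b u_z(v(b))=4EN(z)$, where the sum is over all stubs.
\end{proposition}
\begin{proof}
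By Euler's formula, $\phi_G(\omega)$ is proportional to $2^{\#\text{loops}}$. Orient each loop with the primal cluster on its left. It turns left at closed edges and stubs, and right at open edges. Left turns minus right turns is $4$ for a counterclockwise loop and $-4$ for a clockwise loop. Give each turn the value $\pm1$ times the winding number of its loop around $z$, with $+$ for left. The values add up to $4N(z)$.

Fix an edge $e$ of $G$ and pair the configurations that differ only at $e$. In one of them the two turns at $e$ belong to different loops, with winding numbers $n_1$ and $n_2$. In the other, which is half as likely, they have the opposite direction and belong to one loop with winding number $n_1+n_2$. So the turns at $e$ contribute zero on average. The turn at a stub $b$ lies on the outer boundary of the cluster of $v(b)$, and it contributes $u_z(v(b))$ on average.
\end{proof}

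Let $B(v,\rho)$ be a ball in the hyperbolic metric of $\Omega_G$. Put $B(v)=B(v,1)$ and
\[p_v(S)=\phi_G[S\lr B(v)].\]
The graph $G$ stays at Euclidean distance at least $1/2$ from $\partial\Omega_G$, so each half-edge has hyperbolic length at most $2$. We need two more geometric facts.

(G1) Every point $x$ of a hyperbolic geodesic between two vertices is at bounded hyperbolic distance from a vertex. Indeed, some crosscut through $x$ of length at most $C\operatorname{dist}(x,\partial\Omega_G)$ separates the two vertices \cite[Corollary 4.18]{Pom92}. It must meet $G$, so $\operatorname{dist}(x,\partial\Omega_G)\ge c$.

(G2) For each $\rho$ there are $\rho'$ and $c(\rho)>0$ such that the following has probability at least $c(\rho)$, for any vertex $v$ and any configuration outside $B(v,\rho')$. Some connected open subgraph of $B(v,\rho')$ meets $B(v')$ and has $v'$ in its fill, for every vertex $v'\in B(v,\rho)$. This follows from RSW if $v$ is many lattice steps from the boundary, and from finite energy otherwise.

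By (G2) and FKG, for $v'\in B(v,\rho)$ and sets $S,S_i$ outside $B(v,\rho')$,
\begin{gather}
\phi_G[S\lr B(v,\rho)]\le C(\rho)\min\{p_{v'}(S),u_{v'}(S)\},\label{eqharn}\\
\phi_G[\text{one cluster meets }S_1,\dots,S_k]\ge c\prod_i p_v(S_i).\label{eqglue}
\end{gather}
Both bounds persist under conditioning on edges outside $B(v,\rho')$.

A \textbf{tube} is a conformal map of $\Omega_G$ onto $\mathbb R\times(0,\pi)$. Let $t$ be its real part, and let $E[a,b)$ be the set of edges whose midpoints satisfy $a\le t<b$. Let $V_a$ be the set of vertices incident to both $E(-\infty,a)$ and $E[a,\infty)$. Then $|t-a|\le2$ on $V_a$. A \textbf{crossing cluster} of $E[a,b)$ is a cluster of $\omega\cap E[a,b)$ that meets $V_a$ and $V_b$.

\begin{lemma}\label{lemdecay}
Consider the random-cluster measure on any subset of $E[a,b)$, with any wiring of $V_a\cup V_b$ and free boundary conditions elsewhere. Then $V_a\lr V_b$ has probability at most $Ce^{-c(b-a)}$.
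\end{lemma}
\begin{proof}
By subdivision it suffices to obtain the bound $1/2$ when $b-a$ is large. We pass to a Euclidean annulus, as in \cite{KS17}. Let $Q=\{a+3<t<b-3\}$. Let $r$ be the infimum of the lengths of crosscuts joining the two sides of $Q$ on $\partial\Omega_G$, and let $\sigma$ be one of length less than $2r$. If $r<1/2$, then $\sigma$ misses $G$ and there is no crossing.

Suppose a curve in $Q$ of diameter at most $Kr$ joins the two ends of $Q$. The Euclidean metric on its $r$-neighborhood then shows that the extremal length $\pi/(b-a-6)$ of the crosscuts is at least $cK^{-2}$. So if $b-a$ is large in terms of $K$, one end of $Q$ cannot be reached from $\sigma$ inside $Q$ without going to distance $Kr/4$. On that side of $\sigma$, a crossing traverses an annulus of radii $2r$ and $Kr/4$ in a region whose remaining boundary is free. Comparison with the wired annulus and RSW give the bound for large $K$.
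\end{proof}

\begin{lemma}\label{lemmix}
There is $R_0$ such that $\phi_G[A\cap A']\asymp\phi_G[A]\phi_G[A']$ whenever $A$ depends on $E(-\infty,a)$ and $A'$ depends on $E[a+R_0,\infty)$.
\end{lemma}
\begin{proof}
Let $\alpha,\omega,\eta$ be configurations on the left, middle and right sets of edges. Let $\phi^\alpha$ be the law of $\omega$ given $\alpha$ and $\eta=\emptyset$. The function $g(\omega)=4^{k(\omega\cup\eta)-k(\omega)}$ is increasing. The probability of $(\alpha,\eta)$ is a function of $\alpha$ times $2^{|\eta|}\phi^\alpha[g(\alpha\cup\omega)]$. So it is enough to show that
\[\phi^\emptyset[g(\omega)]\le\phi^\alpha[g(\alpha\cup\omega)]\le2\phi^\emptyset[g(\omega)].\]
The first inequality holds by monotonicity. By Lemma \ref{lemdecay}, for large $R_0$ at least half of the middle term comes from $\omega$ with no crossing cluster. For such $\omega$, the value $g(\alpha\cup\omega)$ is unchanged if we erase $\alpha$ and the clusters of $V_a$ in $\omega$. Given those clusters, the rest of $\omega$ is dominated by $\phi^\emptyset$. This gives the second inequality.
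\end{proof}

\subsection{CLE$_4$ and its metric}\label{seccle}
We use the following known results.

(A) If lattice domains in $\delta\mathbb Z^2$ converge in the Carath\'eodory sense to a simply connected domain $U$, then their loops converge in law to nested CLE$_4$ in $U$, uniformly up to parametrization \cite[Theorem 1.1]{ADHLM26}. We use this only for the loops that meet a given compact subset of $U$.

(B) The decrements of log conformal radius along the nested CLE$_4$ loops around a point are i.i.d.\ with mean $\pi^2$ \cite{SSW09}.

(C) Let $D(x,\varepsilon)$ be the half-disk in $\mathbb H$ with center $x\in\mathbb R$ and radius $\varepsilon$. There is a function $w_0(\varepsilon)$, regularly varying of index $1$, such that the intensity of outermost loops meeting $D(x,\varepsilon)$, divided by $w_0(\varepsilon)$, converges to a measure $\mu_x$ on simple loops pinned at $x$. Also $\mu_x$ is the limit of $\varepsilon^{-1}$ times the law of SLE$_4$ from $x$ to $x+\varepsilon$. Both limits are taken on curves of radius bounded below, in the Hausdorff topology. See \cite[Sections 4 and 6]{SW12} and \cite{WW13}. The loops of radius at least $R$ have mass proportional to $1/R$. The loops around $\zeta$ have mass $H(\zeta,x)=\operatorname{Im}\zeta/(\pi|\zeta-x|^2)$. We also use the restriction property of CLE$_4$ and its monotonicity in the domain \cite{SW12}.

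(D) The measure $\mu=\int\mu_x\,dx$ is M\"obius invariant, so it is also defined in the unit disk $\mathbb D$. Take a Poisson process of intensity $dt\otimes\mu$, stopped at its first loop around $0$. To each earlier loop attach the conformal map $\psi$ from $\mathbb D$ onto its exterior in $\mathbb D$, with $\psi(0)=0$ and $\psi'(0)>0$. Compose these maps in chronological order, first for the loops meeting $(1-\varepsilon)\mathbb D$ and then letting $\varepsilon\to0$. This gives decreasing domains and a final loop around $0$, labeled by its time. Explorations towards different points are coupled to agree until the points are separated, and to be independent afterwards. This is the \textbf{uniform exploration} of \cite{WW13}, and its loops form a CLE$_4$.

(E) The metric $d$ is a conformally invariant measurable function of the outermost loops. Let $\cB_t(\ell)$ be the closure of the union of the interiors of the loops within distance $t$ of $\ell$. Let $d(\ell,\partial U)$ be the first time it meets $\partial U$. The following hold \cite[Section 1.4]{KKMT3}.
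\begin{itemize}
\item[(E1)] The loops with labels $d(\ell,\partial U)$ have the law of the uniform exploration.
\item[(E2)] Any two loops are joined by a geodesic. This is a path in which points of loops are dense, and whose length, computed along the loops that it visits, is their distance. Moreover $\cB_r(\ell)\cap\cB_s(\ell')\neq\emptyset$ implies $d(\ell,\ell')\le r+s$.
\item[(E3)] Remove from a fixed simply connected $V\subset U$ the closed interiors of the loops not contained in $V$. In each remaining component, the internal metric of $d$ is the CLE$_4$ metric of that component.
\end{itemize}
By (E2) balls are connected. Also, if $d(\ell,\ell')\le r+s$, then $\cB_r(\ell)$ and $\cB_s(\ell')$ cover a geodesic and hence intersect.

A \textbf{frame} is a conformal map from $\mathbb D$ or $\mathbb H$ onto $\Omega_G$. Its \textbf{center} $o$ is the vertex nearest to the image of $0$ or $i$, and its \textbf{size} is $L(G,o)$. We identify subsets of $\Omega_G$ with their preimages. By Beurling's estimate, the diameters of edges and stubs in $\mathbb D$ tend to zero uniformly as the size grows.

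Given $z$, put $G^{(0)}=G$. Let $G^{(j+1)}$ be the component of $z$ after the outermost cluster around $z$ is deleted from $G^{(j)}$, and stop if that cluster contains $z$. Put $L_j=L(G^{(j)},z)$, with the value $-1$ after stopping.

\begin{lemma}\label{lemcle}
Along any sequence of frames of size tending to infinity, the loops converge in $\mathbb D$ to nested CLE$_4$. The variable $L_0-L_1$ has a uniformly exponential tail. As $L=L(G,z)\to\infty$, its mean tends to $2\pi^2$, and $EN(z)\sim L/\pi^2$.
\end{lemma}
\begin{proof}
After rescaling, every subsequence has a further subsequence that converges in the Carath\'eodory sense. So (A) covers the loops that meet $(1-\varepsilon)\mathbb D$. An open path of diameter $r$ outside $(1-\varepsilon)\mathbb D$ crosses $cr/\varepsilon$ disjoint half-annuli of a fixed large modulus, taken from one of $O(1/r)$ deterministic families. By Lemma \ref{lemdecay} this has vanishing probability as $\varepsilon\to0$.

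If an open circuit around $z$ surrounds a dual circuit around $z$, then $G^{(1)}$ contains the inside of the dual circuit. So RSW gives the tail bound, and (B) gives the limit of the mean. Each level $j$ but the last accounts for two loops. The number of levels with $L_j\le A$ is bounded in terms of $A$. Optional stopping now gives $EN(z)\sim L/\pi^2$.
\end{proof}

When we pass to the limit in hitting probabilities, we use that loops are tangent to a fixed disk or half-disk with probability zero. This follows from conformal invariance and Fubini's theorem.

\section{Factorization of boundary connections}\label{secfac}
Fix a tube. If there are vertices far to both sides of level $a$, then (G1) gives a vertex $v_a$ at bounded hyperbolic distance from $a+i\pi/2$. Part (i) of the next lemma is modeled on the Carleson estimate for harmonic functions; compare \cite{CFMS81}.

\begin{lemma}\label{lemqm}
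There is $R$ with the following property. Let $a\le b$, and let $S\subset\{t\le a-R\}$ and $Z\subset\{t\ge b+R\}$ be nonempty. Let $P$ be $\phi_G$ conditioned on the states of some edges outside $E[a-R,b+R)$. Then
\begin{itemize}
\item[(i)] $P[S\lr V_a]\asymp P[S\lr B(v_a)]$;
\item[(ii)] $P[S\lr Z]\asymp P[S\lr V_a]\,P[V_a\lr Z]$;
\item[(iii)] $P[S\lr Z,\ E[a,b)\text{ has two crossing clusters}]\le Ce^{-c(b-a)}P[S\lr Z]$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The lower bound follows from \eqref{eqharn}, applied with $v'=v_{a+C}$. For the upper bound, map to $\mathbb H$ so that level $a-2$ becomes the unit semicircle and $S$ lies outside it. Let $m(x,y)$ be the probability that an open path from $S$ meets the closure of $D(x,y)$. Let $m'(x,y)$ be the probability that such a path meets the semicircle bounding $D(x,y)$ at height at least $\theta y$. Then
\[m(x,y)\le m'(x,y)+\sum_\pm m(x\pm y,2\theta y)\le m'(x,y)+C\theta^c\sum_\pm m(x\pm y,y/4),\]
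where the last step is Lemma \ref{lemdecay} in the half-annuli around $x\pm y$.

Iterate from $(x,y)=(0,1)$. All the semicircles stay in $\{1/2<|\zeta|<2\}$. In generation $k$, the part at height at least $\theta y$ has hyperbolic length $C(\theta)$ and lies within distance $C(\theta)+Ck$ of $v_a$. Chaining \eqref{eqharn} along geodesics, which (G1) allows, gives
\[m'(x,y)\le C(\theta)C_0^k\,P[S\lr B(v_a)],\]
with $C_0$ independent of $\theta$. The iteration terminates, because $G$ is compact in $\Omega_G$. Choose $\theta$ with $2C\theta^cC_0<1/2$ and sum over the generations.

For (ii) and (iii) we enlarge $R$. By (i) and \eqref{eqharn}, shifting $a$ by a bounded amount changes $P[S\lr V_a]$ by a bounded factor. Lemma \ref{lemmix} holds for $P$ too, since the conditioning splits into a left event and a right event.

(ii) The lower bound follows from (i) and \eqref{eqglue}. For the upper bound, apply Lemma \ref{lemmix} to the events $S\lr V_{a-R_0}$ and $V_a\lr Z$.

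(iii) We may assume that $b-a$ is large. Reveal the clusters of $V_a$ in $E[a,b)$ until one crosses. By Lemma \ref{lemdecay}, a second one then crosses with probability at most $Ce^{-c(b-a)}$. So by Lemma \ref{lemmix} the left side is at most
\[Ce^{-c(b-a)}P[S\lr V_a]\,P[V_a\lr V_b]\,P[V_b\lr Z].\]
Applying (i) once at each end gives $P[V_a\lr V_b]\le CP[B(v_{a+C})\lr B(v_{b-C})]$. By (i), (G2) and FKG, the product of the three probabilities is then at most $CP[S\lr Z]$.
\end{proof}

We record two consequences. In a frame with center $o$, suppose that $S_1,\dots,S_k$ lie in disjoint half-disks, each deep inside its own half-disk (a neighborhood of $\infty$ counts as a half-disk). Then
\begin{equation}\label{equp}
u_o(S_i)\asymp p_o(S_i),\qquad \phi_G[\text{each }S_i\text{ is connected out of its half-disk}]\le C\prod_ip_o(S_i).
\end{equation}
The constants depend only on the half-disks. This follows from \eqref{eqharn} and Lemmas \ref{lemmix} and \ref{lemqm}(i).

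The next lemma is a ratio limit theorem of the type used for incipient infinite clusters \cite{Kes86,BS17}.

\begin{lemma}\label{lemratio}
For nonempty $S,\tilde S\subset\{t\le0\}$ there is a number $r(S,\tilde S)>0$ such that
\[\phi_G[S\lr Z\mid\eta]=(1+O(e^{-cb}))\,r(S,\tilde S)\,\phi_G[\tilde S\lr Z\mid\eta]\]
for all $b\ge C$, all configurations $\eta$ on $E[b,\infty)$ and all $Z\subset\{t\ge b-2\}$.
\end{lemma}
\begin{proof}
Call the two conditional probabilities $h(\eta,Z)$ and $\tilde h(\eta,Z)$. Let $[m_b,M_b]$ be the smallest interval containing all values of $h/\tilde h$ at level $b$. By Lemmas \ref{lemqm}(ii) and \ref{lemmix}, $h$ and $\tilde h$ vanish together, and $M_b\le Cm_b$.

Let $b'=b+l+4R$, with $l$ a large constant, and let $(\eta',Z)$ be given at level $b'$. The ratio at $(\eta',Z)$ is the average of the ratios at $(\eta,Z)$ over the extensions $\eta$ of $\eta'$ to $E[b,\infty)$. The weights are proportional to $\phi_G[\eta\mid\eta']\tilde h(\eta,Z)$. In particular the intervals are nested.

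Let $\xi$ be the restriction of $\eta$ to $E[b,b+l)$. By Lemma \ref{lemqm}(iii), at least half of the weight is carried by those $\xi$ that have a unique crossing cluster $\Gamma$. For such $\xi$, the wiring that $\eta$ induces on $V_b$ depends on $\xi$ alone. Hence $h(\eta,Z)=h(\xi)\mathbf 1\{\Gamma\lr Z\text{ in }\eta\}$ for a function $h(\xi)$, and likewise for $\tilde h$. With $a=b+l+2R$, Lemmas \ref{lemqm}(ii) and \ref{lemmix} show that the total weight of $\xi$ is
\[\tilde h(\xi)\,\phi_G[\xi,\ \Gamma\lr Z\mid\eta']\asymp\tilde h(\xi)\,\phi_G[\xi,\ \Gamma\lr V_a]\cdot\phi_G[V_a\lr Z\mid\eta'].\]
So the normalized weights dominate $c$ times a probability measure on such $\xi$ that does not depend on $(\eta',Z)$. It follows that $M_{b'}-m_{b'}\le(1-c)(M_b-m_b)$. Take $r(S,\tilde S)$ in the intersection of the intervals.
\end{proof}

Now take a frame on $\mathbb H$ with center $o$. For $S\subset D(x,\varepsilon)$, put
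\[w(S)=u_o(S)/H(i,x).\]

\begin{proposition}\label{propfac}
Let $S\subset D(x,\varepsilon)$, $S'\subset D(x',\varepsilon)$ and $Z\subset\{|\zeta|>1/\varepsilon\}$ be nonempty sets of vertices. Let $A_1,\dots,A_k$ be fixed closed disks or points in $\mathbb H$. Then
\begin{itemize}
\item[(i)] the probability that some cluster meets $S$ and has a fill meeting every $A_j$ is
\[\big(\mu_x[\text{the fill meets every }A_j]+o(1)\big)\,w(S);\]
\item[(ii)] $\phi_G[S\lr Z]/w(S)=(1+o(1))\,\phi_G[S'\lr Z]/w(S')$;
\item[(iii)] $\phi_G[S\lr Z,\ S'\lr Z]=(1+o(1))\,\phi_G[S\lr Z]\,w(S')/|x-x'|$.
\end{itemize}
Here the size of the frame tends to infinity first, and then $\varepsilon\to0$. The errors are uniform in the sets and in bounded $x,x'$, with $|x-x'|$ bounded below in (iii).
\end{proposition}
\begin{proof}
By passing to subsequences we may assume that $x$ and $x'$ are fixed.

\emph{Step 1: replacing the sets.} Consider one of three properties of a cluster: its fill meets every $A_j$; it meets $Z$; it meets both $Z$ and $S'$. Put $q=1$, $p_o(Z)$ or $p_o(Z)p_o(S')$ respectively. Let $\Phi(S)$ be the probability that some cluster meeting $S$ has the property. We claim that for $S,\tilde S\subset D(x,\varepsilon)$,
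\begin{equation}\label{eqrep}
\Phi(S)=r(S,\tilde S)\,\Phi(\tilde S)+O(\varepsilon^cp_o(S)q).
\end{equation}

Use the tube with $t=\log(|\zeta-x|/\varepsilon)$. Let $\eta$ be the configuration outside $D(x,\varepsilon^{1/2})$, and let $Z_\eta$ be the union of the clusters of $\eta$ that have the property. Then $S\lr Z_\eta$ implies the event defining $\Phi(S)$. The converse holds if the half-annulus of radii $\varepsilon^{1/2}$ and $\varepsilon^{1/4}$ has a unique crossing cluster. Indeed, excursions into $D(x,\varepsilon^{1/2})$ can then be rerouted through that cluster, and this does not change winding numbers around points of the $A_j$. By Lemmas \ref{lemmix} and \ref{lemqm}, configurations with two crossing clusters contribute $O(\varepsilon^cp_o(S)q)$. Lemma \ref{lemratio}, averaged over $\eta$, now gives \eqref{eqrep}; note that it also gives $r(S,\tilde S)p_o(\tilde S)\asymp p_o(S)$.

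For the last two properties, and for $\Phi=u_o$, we have $\Phi(S)\ge cp_o(S)q$ by \eqref{eqharn} and \eqref{eqglue}. So the error in \eqref{eqrep} is then a relative error. The same argument replaces $S'$ or $Z$. The two-cluster bound near $\infty$ also shows that in (iii) we may require a single cluster to meet all three sets.

The factors $r$ cancel between the two sides of (i), (ii) and (iii). Up to errors $O(\varepsilon^c)$, we may therefore take
\[S=D(x,\varepsilon_1),\qquad S'=D(x',\varepsilon_2),\qquad Z=\{|\zeta|>\varrho\},\]
for any $\varepsilon_1,\varepsilon_2,1/\varrho\le\varepsilon$. These sets are attached to the boundary, so only outermost clusters matter. By Lemma \ref{lemcle} we may pass to CLE$_4$. Letting $\varepsilon_1,\varepsilon_2\to0$ and then $\varrho\to\infty$ in (C) proves (i) and (ii).

\emph{Step 2: the constant in (iii).} Let $K$ be the hull of $S'$ and the loops meeting it. Let $g_K:\mathbb H\setminus K\to\mathbb H$ be conformal with $g_K(\zeta)\sim\zeta$ at infinity. Given $K$, the loops in $\mathbb H\setminus K$ form a CLE$_4$. Divide the conditional probability that one of them meets $S$ and $Z$ by the corresponding probability in $\mathbb H$. The ratio is at most $1$. By (C) it tends to $g_K'(x)$ as $\varepsilon_1\to0$ and then $\varrho\to\infty$. The event that two loops meet both $S$ and $Z$ is negligible in this limit. So, given that a loop meets $S$ and $Z$, the probability that it meets $S'$ tends to $E[1-g_K'(x)]$.

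Now let $\varepsilon_2\to0$. For small $K$ we have $1-g'_K(x)\le C(\operatorname{diam}K)^2$. By scaling and regular variation, $P[\operatorname{diam}K>s]\le Cw_0(\varepsilon_2)s^{-3/2}$ for $s\le1$. So small hulls are negligible. A large hull consists, with probability tending to one, of one large loop and a vanishing remainder. Thus (C) gives
\[E[1-g_K'(x)]/w_0(\varepsilon_2)\to\mu_{x'}[1-g_\gamma'(x)].\]

It remains to show that this integral is $1/|x-x'|$. Consider SLE$_4$ from $0$ to $\infty$, with Loewner maps $g_t$ and driving function $W_t$. For $0<y_1<y_2$, put $X_j=g_t(y_j)-W_t$ and
\[Q_t=g_t'(y_1)g_t'(y_2)(y_2-y_1)^2/(X_2-X_1)^2.\]
Then $d\log Q_t=-2(X_1^{-1}-X_2^{-1})^2dt$. By It\^o's formula, $\log(X_1/X_2)$ is a local martingale with bracket $4\int(X_1^{-1}-X_2^{-1})^2dt$. So $Q_tX_1/X_2$ is a bounded martingale. Since $X_2-X_1$ decreases and $\limsup X_1=\infty$, its limit is $Q_\infty$. Hence $EQ_\infty=y_1/y_2$.

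The variable $Q_\infty$ is the factor by which removing the curve reduces the boundary Poisson kernel between $y_1$ and $y_2$. By conformal invariance, SLE$_4$ from $0$ to $s$ therefore satisfies $E[1-g'_\gamma(y)]=s/y$ for $y>s$. Divide by $s$ and let $s\to0$, discarding small curves as above. This gives $\mu_0[1-g_\gamma'(y)]=1/y$, as required.
\end{proof}

\begin{lemma}\label{lemfirst}
As $L=L(G,z)\to\infty$, uniformly over arcs $I$,
\[\sum_{b\in I}u_z(v(b))=\Big(\frac{4|I|}{\pi^2}+o(1)\Big)L.\]
\end{lemma}
\begin{proof}
Use a frame on $\mathbb D$ centered at $z$, and put mass $u_z(v(b))/L$ at the tip of each stub $b$. Let $\nu$ be a subsequential limit of these measures. Fix $\zeta\in\mathbb D$. By Proposition \ref{propfac}(i), $u_\zeta(v(b))/u_z(v(b))$ is uniformly close to the Poisson kernel from $\zeta$ to the tip of $b$. Proposition \ref{propid} at $\zeta$ and Lemma \ref{lemcle} then show that the Poisson integral of $\nu$ equals $4/\pi^2$ at $\zeta$. This holds for every $\zeta$, so $\nu$ is uniform with mass $4/\pi^2$.
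\end{proof}

\section{The probability of touching the boundary}\label{sectouch}
Let $F:\mathbb D\to\Omega_G$ be conformal with $F(0)=z$, and put $Z=B(z)$ and $L=L(G,z)$. For a dyadic arc $I$ with midpoint $\xi_I$, let $\zeta_I=(1-|I|)\xi_I$. Let $o_I$ be the vertex hyperbolically nearest to $\zeta_I$. Define
\[\lambda_I=\phi_G[Z\lr S_I],\qquad\beta_I=\sum_{b\in I}\phi_G[Z\lr v(b)],\qquad p_I=p_{o_I}(Z),\]
\[\Lambda(I)=\log|I|+\big(\text{the average of }\log|F'|\text{ over }I\big).\]
The averages form Makarov's martingale \cite{Mak90}. The average over $I$ differs from $\log|F'(\zeta_I)|$ by $O(1)$. To see this, move the integral of $\log F'$ to the other three sides of the Carleson box over $I$, and use $|F''/F'|\le C/(1-|\zeta|)$. Thus $\Lambda(I)$ is the log conformal radius at $F(\zeta_I)$, up to $O(1)$. If $J,J'$ are the halves of $I$, then
\begin{equation}\label{eqmak}
\tfrac12(\Lambda(J)+\Lambda(J'))=\Lambda(I)-\log2,\qquad|\Lambda(J)-\Lambda(I)|\le C.
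\end{equation}

The \textbf{frame of $I$} is the frame on $\mathbb H$ that sends $[0,1]$ to $I$ and $\infty$ to $-\xi_I$. In it, $Z\subset\{|\zeta|>c/|I|\}$. Suppose that $|I|\to0$ and $\Lambda(I)\to\infty$, and put $M=\pi^2\beta_I/(4\Lambda(I))$. In this frame, Lemma \ref{lemfirst} says that $\sum w(v(b))$ over a fixed interval is asymptotic to $4\Lambda(I)/\pi^2$ times its length. So by Proposition \ref{propfac}(ii), the dyadic arcs $K\subset I$ of relative length $2^{-k}$ satisfy
\begin{equation}\label{eqbeta}
\beta_K=(1+o(1))2^{-k}\beta_I,\qquad w(S_K)=(1+o(1))\lambda_K/M.
\end{equation}
The first formula holds for each fixed $k$. In the second, $k\to\infty$ last.

Call $I$ \textbf{high} if $|I|\le1/\Lambda_0$ and $\Lambda(I)\ge\Lambda_0$, where $\Lambda_0$ is a large constant. There are finitely many high arcs. For high arcs $K\subset I$ with $|K|=2^{-j}|I|$, Lemmas \ref{lemdecay}, \ref{lemqm} and \ref{lemfirst} give
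\begin{equation}\label{eqcomp}
\beta_I\asymp p_I\Lambda(I),\qquad\lambda_I\asymp p_I\,p_{o_I}(S_I),\qquad p_K\le C2^{-cj}p_I.
\end{equation}
In particular $M\asymp p_I$. We will show that
\[a_I:=\frac{2\Lambda(I)^2\lambda_I}{\pi^2\beta_I}\]
tends to $1$. We start with a lower bound of the right order.

\begin{lemma}\label{lemsecond}
If $\Lambda_0$ is large, then $a_I\ge c$ for all high arcs $I$.
\end{lemma}
\begin{proof}
Let $Y$ be the number of stubs $b$ with $Z\lr v(b)$. We first prove that $EY^2\le CL^3$ for large $L$. By \eqref{eqharn}, finite energy and Proposition \ref{propid}, every vertex $o$ satisfies
\[\sum_bp_o(v(b))\le C(1+L(G,o)).\]
In particular $EY\le CL$.

Let $\mathcal K$ be the set of dyadic arcs $K$ for which $\zeta_K$ is within a fixed large hyperbolic distance of $o_K$. Given stubs $b,b'$, (G1) gives $K\in\mathcal K$ with $o_K$ at bounded distance from the center of the hyperbolic triangle $z,v(b),v(b')$. Those corners that are far from $o_K$ lie in well separated directions from it. Those at bounded distance are connected to $B(o_K)$ with probability at least $c$ (for the corner $z$, read $Z$). So \eqref{equp} gives
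\[\phi_G[Z\lr v(b),\ Z\lr v(b')]\le Cp_K\,p_{o_K}(v(b))\,p_{o_K}(v(b')).\]
Therefore
\begin{equation}\label{eqsecond}
EY^2\le C\sum_{K\in\mathcal K}p_K(1+L(G,o_K))^2.
\end{equation}

The arcs with $|K|>1/\Lambda_0$ contribute $O(L^2)$. If $K\in\mathcal K$ and $\Lambda(K)\le\Lambda_0+C$, then some stub $b$ is at bounded distance from $o_K$, and $p_K\le C\phi_G[Z\lr v(b)]$ by finite energy. Each stub arises from boundedly many $K$. So these arcs satisfy $\sum p_K\le CL$.

By \eqref{eqcomp}, the high arcs contribute at most $C\sum\beta_K\Lambda(K)$ to \eqref{eqsecond}. Since $2\log2>1$, \eqref{eqmak} and \eqref{eqbeta} show that a high arc $K$ with halves $J,J'$ satisfies
\[\beta_K\Lambda(K)\le\beta_K\Lambda(K)^2-\beta_J\Lambda(J)^2-\beta_{J'}\Lambda(J')^2.\]
So the sum is at most $\sum\beta_K\Lambda(K)^2$, taken over the high arcs whose parent is not high. Boundedly many of these have a parent longer than $1/\Lambda_0$, and each contributes $O(L^3)$. The others have $\Lambda(K)\le\Lambda_0+C$ and contribute $O(L)$ in total. This proves $EY^2\le CL^3$.

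By Lemma \ref{lemfirst}, \eqref{equp} and the Cauchy--Schwarz inequality, $p_z(S_A)\ge c/L$ for large $L$ and any arc $A$ of harmonic measure bounded below. Apply this with $o_I$ in place of $z$ and $A=I$, enlarging $\Lambda_0$ if necessary. Then \eqref{eqcomp} gives the lemma.
\end{proof}

\begin{proposition}\label{propric}
As $|I|\to0$ and $\Lambda(I)\to\infty$, we have $a_I\to1$, uniformly in $G$ and $z$.
\end{proposition}
\begin{proof}
The halves $J,J'$ of $I$ satisfy the exact relation
\begin{equation}\label{eqrec}
\lambda_I=\lambda_J+\lambda_{J'}-\Theta_I,\qquad\text{where }\Theta_I=\phi_G[Z\lr S_J,\ Z\lr S_{J'}].
\end{equation}
Fix $\varepsilon\in(0,1/2)$, and let $\theta$ be a small multiple of $\varepsilon$. Define
\[h_n^+(x)=\frac{(1+\varepsilon)\pi^2}{2x^2}\max\{1,(n/x)^\theta\},\qquad h_n^-(x)=\frac{(1-\varepsilon)\pi^2}{2x^2}\min\{1,(x/n)^\theta\}.\]
It suffices to show that each of the inequalities
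\[\lambda_I\le h_n^+(\Lambda(I))\beta_I,\qquad\lambda_I\ge h_n^-(\Lambda(I))\beta_I\]
holds, for some $n$, for all $G,z$ and all high $I$ with $|I|\le1/n$.

Suppose that one of them fails for every $n$. For each $n$ choose $G,z$ for which it fails, and a shortest arc $I$ that violates it. Write $h=h_n^\pm$ and $\Lambda=\Lambda(I)$. Then $\Lambda\to\infty$. In the first case this is because $\lambda_I\le\beta_I$, and in the second it follows from Lemma \ref{lemsecond}. So the subarcs of $I$ of any fixed depth are eventually high, and they satisfy the inequality. By \eqref{eqmak} and \eqref{eqbeta},
\begin{equation}\label{eqdrift}
h(\Lambda(J))\beta_J+h(\Lambda(J'))\beta_{J'}=h(\Lambda)\beta_I\Big(1+\frac{2\log2+O(\theta)+o(1)}{\Lambda}\Big).
\end{equation}

In both cases we will check that, for each fixed $k$,
\begin{equation}\label{eqequi}
\lambda_K=(1+o(1))2^{-k}\lambda_I\quad\text{for all dyadic }K\subset I\text{ of depth }k.
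\end{equation}
Granting this, \eqref{eqbeta} gives $w(S_K)=(1+o(1))2^{-k}\cdot2a_I/\Lambda$. Sum Proposition \ref{propfac}(iii) over the pairs $K\subset J$, $K'\subset J'$ of depth $k$ that are at distance at least $\eta$ in the frame of $I$. Since $\int_0^{1/2}\int_{1/2}^1(x'-x)^{-1}dx'dx=\log2$, we obtain
\begin{equation}\label{eqpairs}
\sum_{K,K'}\phi_G[Z\lr S_K,\ Z\lr S_{K'}]=(2\log2+o(1))\frac{a_I\lambda_I}{\Lambda}.
\end{equation}
Here $n\to\infty$, then $k\to\infty$, and then $\eta\to0$.

\emph{The upper bound.} By minimality, $\lambda_K\le(1+o(1))2^{-k}\lambda_I$. Since $\lambda_I\le\sum_K\lambda_K$, this gives \eqref{eqequi}. By \eqref{eqrec} and \eqref{eqdrift},
\begin{equation}\label{eqcontra}
\Theta_I\le(2\log2+O(\theta)+o(1))\lambda_I/\Lambda.
\end{equation}
A single pair $K,K'$ gives $\Theta_I\ge ca_I\lambda_I/\Lambda$. So $a_I$ is bounded, and $p_{o_I}(S_I)=O(1/\Lambda)$ by \eqref{eqcomp}.

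Trim each $K$ by deleting its last dyadic piece of relative length $2^{-m}$. By \eqref{eqequi} and subadditivity, this changes \eqref{eqpairs} by a factor $1+O(2^{-m})+o(1)$. The trimmed arcs are at positive distances from each other. Cutting them into short pieces and using \eqref{equp}, we see that $Z$ is connected to three of them with probability $O(M/\Lambda^3)=o(\lambda_I/\Lambda)$. By Bonferroni's inequality, $\Theta_I\ge(2\log2+o(1))a_I\lambda_I/\Lambda$. Since $a_I\ge1+\varepsilon$, this contradicts \eqref{eqcontra}.

Summing the upper bound over the arcs of one fixed generation gives
\begin{equation}\label{eqapriori}
p_z(\partial G)\le C/L(G,z)
\end{equation}
for all $G,z$ with $L(G,z)$ large.

\emph{The lower bound.} We first bound the part of $\Theta_I$ that comes from stubs in $J$ and $J'$ at distance less than $2\eta$. Cover the pairs at distance at least $2^{-\sqrt\Lambda}$ by products $K\times K'$ of arcs of equal depth $j$, whose distance is a large but bounded multiple of their length. There are boundedly many products for each $j$, and $\Lambda(K)\ge\Lambda/2$. By \eqref{equp}, \eqref{eqcomp} and \eqref{eqapriori}, each contributes at most $C2^{-cj}M/\Lambda^2$. A closer pair forces $Z$ to be connected to an arc of depth $\lfloor\sqrt\Lambda\rfloor$ at the midpoint of $I$, which has probability at most $C2^{-c\sqrt\Lambda}M$. Lemma \ref{lemsecond} gives $M\le C\Lambda\lambda_I$. So the total is at most $(C\eta^c+o(1))\lambda_I/\Lambda$.

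With $\eta=1$, the same bound shows that $\Theta_K=O(\lambda_I/\Lambda)$ for $K\subset I$ of fixed depth. Hence $\sum_K\lambda_K=(1+o(1))\lambda_I$ at each fixed depth. By minimality $\lambda_K\ge(1+o(1))2^{-k}\lambda_I$, and \eqref{eqequi} follows.

A union bound and \eqref{eqpairs} now give $\Theta_I\le(2a_I\log2+o(1))\lambda_I/\Lambda$, with $a_I\le1-\varepsilon$. But \eqref{eqrec} and \eqref{eqdrift} give $\Theta_I\ge(2\log2-O(\theta)+o(1))\lambda_I/\Lambda$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmtouch}]
Let $K$ be a short dyadic arc. Apply \eqref{eqrep} with $\Phi=u_z$, and Lemma \ref{lemratio} with $Z=B(z)$, to the sets $S_K$ and $\{v(b)\}$ for $b\in K$. For large $L$ we get
\[u_z(S_K)=(1+O(|K|^c))\frac{\lambda_K}{\beta_K}\sum_{b\in K}u_z(v(b)).\]
By Proposition \ref{propric} and Lemma \ref{lemfirst}, this is $(2+o(1))|K|/L$ as $L\to\infty$ and then $|K|\to0$. Covering $I$ by such arcs gives the upper bound.

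For the lower bound, trim the arcs $K\subset I$ as in the last proof. By \eqref{equp} and \eqref{eqapriori}, $\cC(z)$ touches two of the trimmed arcs with probability $O(L^{-2})$. Bonferroni's inequality finishes the proof.
\end{proof}

\section{Proof of the strong law}\label{seclln}
\begin{lemma}\label{lemexp}
Let $\tau=T_G(\cC(z),\partial)$ and $L=L(G,z)$. Then $\tau/(1+L)$ has a uniformly exponential tail. As $L\to\infty$, $2\tau/L$ converges in law to an exponential variable of mean one.
\end{lemma}
\begin{proof}
For $k<\tau$, let $G_k$ be the component of $z$ after $k$ peelings. Given the first $k$ peelings, $\tau=k+1$ with probability $u_z(\partial G_k)$. By Theorem \ref{thmtouch} and finite energy, this is at least $c/(1+L)$. Moreover $G^{(1)}\subset G_k\subset G$, so by Lemma \ref{lemcle} the variable $\max_{k<\tau}(L-L(G_k,z))$ is tight. Hence, with probability tending to one, all these conditional probabilities are $(2+o(1))/L$.
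\end{proof}

\begin{proof}[Proof of Theorem \ref{thmlln}]
Let $\tau_j$ be the variable $\tau$ in $G^{(j)}$. A path from $z$ to $\partial$ meets each of the nested clusters around $z$, and it can move along them at no cost. So $T_G(z,\partial)=\sum_j\tau_j$.

Fix $\varepsilon>0$ and a large $A$, and let $J$ be the first $j$ with $L_j<A$. The terms with $j\ge J$ add up to at most $C(A)$. For $j<J$, given the past, $L_j-L_{j+1}$ and $2\tau_j/L_j$ have uniformly exponential tails. By Lemmas \ref{lemcle} and \ref{lemexp}, their means are within $\varepsilon$ of $2\pi^2$ and $1$. By the exponential Chebyshev inequality for martingales, with probability at least $1-C(\varepsilon)e^{-c(\varepsilon)L}$ we have
\[|L-L_j-2\pi^2j|\le2\varepsilon L,\qquad\Big|\sum_{i<j}(\tau_i-L_i/2)\Big|\le\varepsilon L^2\qquad\text{for all }j\le\min\{J,L\}.\]
On this event $J=L/(2\pi^2)+O(\varepsilon L)$, and
\begin{equation}\label{eqld}
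T_G(z,\partial)=\frac12\int_0^{L/(2\pi^2)}(L-2\pi^2s)\,ds+O(\varepsilon L^2)=\frac{L^2}{8\pi^2}+O(\varepsilon L^2).
\end{equation}
The same tail bounds give $E\,T_G(z,\partial)^2\le CL^4$ for large $L$.

Under $\phi$, consider the outermost dual circuit around $0$ in the disk of radius $m$. Its inside is a lattice domain with the free measure. By RSW it contains the disk of radius $m^{1-\varepsilon}$, with probability at least $1-Cm^{-c\varepsilon}$. Taking $m=n$ and $m=n^{1/(1-\varepsilon)}$ bounds $c_n$ from below and from above by variables of the form \eqref{eqld}. So for each $\varepsilon>0$,
\[\phi\big[|c_n-(\log n)^2/(8\pi^2)|>\varepsilon(\log n)^2\big]\le C(\varepsilon)n^{-c(\varepsilon)}.\]
The Borel--Cantelli lemma along $n=2^k$ and the monotonicity of $c_n$ give the almost sure limit. Comparison with the free measure in a box gives $Ec_n^2\le C(\log n)^4$, so the means converge too.
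\end{proof}

\section{Convergence to the uniform exploration}\label{secexp}
This section is a lattice counterpart of the convergence of metric balls from the boundary proved in \cite{KKMT1} for $\kappa\downarrow4$. We identify a fill with the union of the closed unit squares centered at its vertices. Closed subsets of $\mathbb D$ carry the Fell topology.

For closed $K\subset\mathbb D$, put $\cp(K)=-E\log|W|$, where $W$ is the point at which Brownian motion from $0$ hits $K\cup\partial\mathbb D$. This function is increasing and subadditive. If $K\cup\partial\mathbb D$ is connected, it is minus the log conformal radius of $\mathbb D\setminus K$ seen from $0$.

\begin{lemma}\label{lemstep}
Take frames on $\mathbb D$ centered at $z$, with size $L\to\infty$.
\begin{itemize}
\item[(i)] Fix $\rho$, and let $z'$ be a vertex at hyperbolic distance $s\ge0$ from $z$ with $L(G,z')=L+O(1)$. The probability that two touching clusters have fills meeting $B(z,\rho)\cup B(z',\rho)$ is $O(L^{-2})$. The probability that the fill of one touching cluster meets both balls is at most $(Ce^{-s/2}+o(1))/L$.
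\item[(ii)] The intensity of the fills of touching clusters, multiplied by $L/2$, converges vaguely to that of the filled loops under $\mu$.
\item[(iii)] The union $K_\varepsilon$ of those fills of touching clusters that avoid $(1-\varepsilon)\mathbb D$ satisfies $E\cp(K_\varepsilon)\le(C\varepsilon+o(1))/L$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) By \eqref{eqharn} and Theorem \ref{thmtouch}, the fill of some touching cluster meets one of the balls with probability $O(1/L)$. Reveal touching clusters until this happens. The rest of the configuration is dominated by $\phi_G$, so each further such cluster costs another factor $O(1/L)$.

For the second claim, cut the boundary into two arcs along the perpendicular bisector of $z$ and $z'$. Each arc has harmonic measure $O(e^{-s/2})$ from one of the two points. Apply \eqref{eqharn} and Theorem \ref{thmtouch} at that point.

(ii) Sum Proposition \ref{propfac}(i) over short arcs, as in the proof of Theorem \ref{thmtouch}. With (i), this gives the convergence of the mass of the fills that meet each of finitely many given disks. By inclusion--exclusion, the mass of the fills that meet a finite union of disks converges too. This implies vague convergence \cite{Mol05}.

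(iii) A Whitney box of side $r$ has $\cp$ at most $Cr^2$. If $r\ge e^{-\sqrt L}$, the log conformal radius at its center is at least $L/2$. So it meets the fill of a touching cluster with probability $O(1/L)$. There are $O(1/r)$ boxes of side $r$, and we sum over dyadic $r\le C\varepsilon$. The smaller boxes lie in an annulus with $\cp$ at most $Ce^{-\sqrt L}$.
\end{proof}

\begin{proposition}\label{propunif}
Let $G_\delta$ converge in the Carath\'eodory sense to a simply connected domain $U\ne\mathbb C$, and let $z_1,\dots,z_k\in U$. The outer boundaries of the $\cC(z_i)$ and the times $\fa^{-1}T(\cC(z_i),\partial)$ converge jointly in law to the loops and labels of the uniform exploration.
\end{proposition}
\begin{proof}
Consider first one point $z$. Let $g_j$ map $\mathbb D$ conformally onto the domain containing $z$ after $j$ peelings, with $g_j(0)=z$ and $g_j'(0)>0$. Write $g_{j+1}=g_j\circ\psi_j$. As in Lemma \ref{lemexp}, we may stop when $\log g_j'(0)$ has dropped by a large constant. Until then the frames $g_j$ have size $2\fa+O(1)$ in lattice units.

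At time $j/\fa$, record the preimages under $g_j$ of the fills deleted in the next peeling. By Lemma \ref{lemstep}(i) and (ii), the conditional intensities converge and simultaneous atoms are negligible. So this point process converges to a Poisson process $\Pi$ of intensity $dt\otimes\mu$, stopped at its first loop around $0$.

Let $\psi_j^\varepsilon$ be the map obtained by deleting only the fills that meet $(1-\varepsilon)\mathbb D$. By the kernel theorem, the compositions of these maps converge to the truncated compositions in (D). We have $\psi_j=\psi_j^\varepsilon\circ\chi_j$. Subadditivity and Lemma \ref{lemstep}(iii) give
\[E\sum_{j\le t\fa}-\log\chi_j'(0)\le Ct\varepsilon+o(1).\]
The Schwarz lemma, applied to $\chi_j(\zeta)/\zeta$, gives $|\chi_j(\zeta)-\zeta|\le C(r)(1-\chi_j'(0))$ on $r\mathbb D$. All our maps send $r\mathbb D$ into itself and contract the hyperbolic metric, so these errors add under composition. Letting $\varepsilon\to0$ shows that $g_{\lfloor t\fa\rfloor}$ converges to the uniform exploration driven by $\Pi$, together with its final loop and label.

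For several points, take a joint subsequential limit $(\Pi^i,U^i_t)_{i\le k}$ of the point processes and the domains. The estimates above are conditional on all earlier peelings. So each $\Pi^i$ is a stopped Poisson process in the joint filtration.

If $z_j\in U^i_{t-}$, the two lattice domains eventually coincide. The atoms of $\Pi^i$ and $\Pi^j$ at time $t$ then describe the same loop. If $z_j\notin U^i_{t-}$, then either the lattice domains are distinct, or the hyperbolic distance from $z_i$ to $z_j$ tends to infinity. By independence in the first case and Lemma \ref{lemstep}(i) in the second, $\Pi^i$ and $\Pi^j$ have no simultaneous atoms at such times.

Restrict $\Pi^j$ to the predictable set of times at which $z_j\notin U^i_{t-}$ for all $i<j$. Complete it by an independent Poisson process at all other times. The resulting $k$ processes are Poisson in a common filtration and have no simultaneous atoms, so they are independent. This is the branching rule in (D).
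\end{proof}

\section{Proof of Theorem \ref{thmmetric}}\label{secmetric}
Work along a subsequence, coupled so that the loops and the countably many rescaled passage times and closed sets used below converge almost surely. By Proposition \ref{propunif}, (E1) and the measurability of $d$,
\[\fa^{-1}T(\cC(z),\partial)\to d(\ell(z),\partial U).\]
Fix $z,z'$ and suppose that $\ell=\ell(z)$ and $\ell'=\ell(z')$ are distinct, since the other case is trivial. Let $\Delta$ be the limit of $\fa^{-1}T(\cC(z),\cC(z'))$, and let $\hat d$ be the minimum in the theorem. We must show that $\Delta=\hat d$. We will recover both from the times at which balls leave simply connected sets.

A \textbf{polygon} is a Jordan domain with closure in $U$, bounded by finitely many horizontal and vertical segments with rational endpoints.

\emph{Step 1: exit times.} For a polygon $V$ containing $z$, we claim that
\begin{equation}\label{eqexit}
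\fa^{-1}T(\cC(z),V^c)\to e_V(\ell):=\inf\{t:\cB_t(\ell)\not\subset V\}.
\end{equation}
We may assume that $\ell\subset V$. Delete the fills of the clusters meeting $V^c$. The remaining component of $z$ is a lattice domain with the free measure. It converges to the component $V'$ of $z$ described in (E3). The passage time from $\cC(z)$ to its boundary is $T(\cC(z),V^c)$. So the limit in \eqref{eqexit} is the distance from $\ell$ to $\partial V'$ in the CLE$_4$ metric of $V'$. By (E3), this is the time at which the internal ball of $\ell$ in $V'$ reaches $\partial V'$.

If $\cB_t(\ell)\subset V$, then by (E2) every loop meeting this ball lies in it. So the ball and its geodesics lie in $V'$, and it equals the internal ball. Conversely, suppose that the internal ball of radius $t$ is compact in $V'$. A geodesic from $\ell$ of length at most $t$ stays in that ball until it leaves $V'$, so it never leaves. Then $\cB_t(\ell)\subset V$. This proves \eqref{eqexit}.

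\emph{Step 2: random subdomains.} Let $H_\delta$ be a random lattice domain containing $z$, obtained by revealing clusters and deleting their fills. Let $H$ be its Carath\'eodory limit at $z$, and let $\tau=\lim\fa^{-1}T_{H_\delta}(\cC(z),\partial)$. We claim that
\begin{equation}\label{eqrandom}
\cB_r(\ell)\subset H\quad\text{for all }r<\tau.
\end{equation}
For every polygon $V$ with $\overline V\subset H$, \eqref{eqexit} gives $e_V(\ell)\le\tau$. By Lemma \ref{lemexp}, $E[\tau\mid H]=1$. Applying the same lemma after deleting the clusters meeting $V^c$ gives $E[e_V(\ell)\mid H]=P[\ell\subset V\mid H]$. By (A) in $H_\delta$, this tends to $1$ as $V\uparrow H$. Hence $\tau=\sup_Ve_V(\ell)$, which gives \eqref{eqrandom}.

\emph{Step 3: $\Delta\ge\hat d$.} Put
\[\sigma=\sup\{s:\cB_s(\ell')\subset U\text{ and }z\notin\Fill(\cB_s(\ell'))\}.\]
Then $\sigma\le\hat d$. For $s<\sigma$, some polygon contains $\cB_s(\ell')$ but not $z$. So $\Delta\ge\sigma$ by \eqref{eqexit}.

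Suppose that $r+\sigma<\hat d$, and take $s_1>\sigma$ with $r+s_1<\hat d$. The connected sets $\cB_r(\ell)$ and $\cB_{s_1}(\ell')$ are disjoint. The second one either surrounds $z$ or meets $\partial U$, and in the latter case $r<d(\ell,\partial U)$. In both cases $\Fill(\cB_r(\ell))$ is compact in $U$ and disjoint from $\cB_{s_1}(\ell')$. It contains $z$, so it is also disjoint from $\Fill(\cB_s(\ell'))$ for $s<\sigma$ and for $s=0$.

Enclose these two fills in polygons with disjoint closures. A path between the two clusters must leave both polygons. So \eqref{eqexit} gives $\Delta\ge r+s$, and therefore $\Delta\ge\hat d$.

\emph{Step 4: $\Delta\le\hat d$.} Paths through $\partial$ give $\Delta\le d(\ell,\partial U)+d(\ell',\partial U)$. It remains to show that $\Delta\le d(\ell,\ell')$, and we may assume that $\Delta>\sigma$.

For a rational point $z''$, consider the innermost cluster whose fill contains both $z'$ and $z''$. Given this cluster, its exterior carries the free measure. For some $z''$ it is eventually equal to $\cC(z')$, so we fix $z''$ and work on that event. For rational $s\ge0$, let $K_s^\delta$ be the union of the fills of the clusters within passage time $s\fa$ of it. The exterior of $K_s^\delta$ also carries the free measure. Let $K_s$ be the limit of $K_s^\delta$. Applying \eqref{eqexit} to polygons close to the fills gives
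\begin{equation}\label{eqballs}
\cB_{s'}(\ell')\subset\Fill(K_s)\subset\Fill(\cB_{s''}(\ell'))\quad\text{for }s'<s<s''<d(\ell',\partial U).
\end{equation}

Take rationals $s>\sigma$ and $r>0$ with $r+s<\Delta$. We will prove that
\begin{equation}\label{eqdisj}
\cB_r(\ell)\cap K_s=\emptyset.
\end{equation}
This is enough. Indeed, for $s'<s_0<\sigma$ with $s_0$ rational, \eqref{eqballs} gives $z\notin\Fill(K_{s_0})$. The connected set $\cB_r(\ell)$ then avoids $\Fill(K_{s_0})$, and hence avoids $\cB_{s'}(\ell')$. So $d(\ell,\ell')\ge r+s'$. If $\sigma=0$, the same holds with $s'=0$ directly. Now let $s'\uparrow\sigma$, $s\downarrow\sigma$ and $r\uparrow\Delta-\sigma$.

To prove \eqref{eqdisj}, define a lattice domain $H_\delta$ as follows. Delete $K_s^\delta$. If $\partial$ is not within passage time $s\fa$ of the starting cluster, draw the horizontal ray from a rightmost vertex of $K_s^\delta$ to the boundary, and delete also the fills of the clusters meeting this ray. Let $H_\delta$ be the remaining component of $z$. Its limit $H$ avoids $K_s$. So by Step 2 it suffices to show that $z$ is not deleted and that $\tau>r$.

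The passage time from $\cC(z)$ to $K_s^\delta$ is at least $(\Delta-s-o(1))\fa$. If $s>d(\ell',\partial U)$, there is no ray, and the same bound holds for the passage time to $\partial$. So $\tau>r$ in this case.

Otherwise $s<d(\ell',\partial U)$ almost surely, and $z\in\Fill(K_s)\setminus K_s$ by \eqref{eqballs}. Consider the component of $z$ in $\Omega_{G_\delta}$ minus $K_s^\delta$ and the ray. Its boundary off $K_s^\delta$ is empty or a single arc. Brownian motion from $z$ must reach $K_s$ before it can leave $\Fill(K_s)$. So, by Beurling's estimate, the harmonic measure of this arc tends to zero. By Wolff's length--area lemma \cite{Pom92}, a crosscut of diameter tending to zero separates the arc from $z$. We may choose this crosscut as a function of $K_s^\delta$.

Suppose that a path outside $K_s^\delta$ joins $\cC(z)$ to the ray or to $\partial$, with passage time at most $2r\fa$. Extend it inside $\cC(z)$ at no cost. It then crosses the annulus of radii $\rho$ and $\varrho$ around the crosscut, for any fixed $\rho<\varrho<\operatorname{diam}(\ell)/3$ and small $\delta$.

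Given $K_s^\delta$, the configuration outside it is dominated by $\phi$. Under $\phi$, take the outermost dual circuit around the center of the annulus in the disk of radius $\varrho$, and the first $m$ nested clusters inside it. For small $\rho/\varrho$, they all surround the inner disk with high probability. By Lemma \ref{lemexp}, the passage time across them, divided by $\fa$, converges to a sum of $m$ independent exponential variables of mean one. Letting $\rho\to0$, then $m\to\infty$ and then $\varrho\to0$, we see that such a path exists with probability tending to zero. So $z$ is not deleted and $\tau>r$ in this case too. This proves \eqref{eqdisj} and Theorem \ref{thmmetric}.\qed

\end{document}
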